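\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmalph}{Theorem}
\renewcommand{\thethmalph}{\Alph{thmalph}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\oo}{\mathfrak o}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbf}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\N}{\mathrm N}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}

\title{Prime values of binary quadratic forms on orbits of Kleinian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

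\begin{abstract}
Let $\oo$ be the ring of integers of an imaginary quadratic field, and let $\Gamma\subset \SL_2(\oo)$ be a finitely generated group whose limit set is the whole sphere. We prove that an irreducible binary quadratic form over $\oo$ takes the expected number of prime values on every orbit of $\Gamma$ in $\oo^2$ with no local obstruction. The associated quartic form over $\Z$ therefore has saturation number one, as the affine sieve predicts. The theorem covers all non-congruence subgroups of finite index in Bianchi groups, and the thin surface groups that arise as virtual fibres. We deduce it from a theorem on cancellation in sums over primes twisted by a non-congruence unitary representation of $\SL_2(\oo)$.
\end{abstract}

\maketitle

\section{Introduction}

Bourgain, Gamburd and Sarnak \cite{BGS} proposed an extension of the classical conjectures on prime values of polynomials to orbits of groups of integer matrices. The \emph{saturation number} of a polynomial on an orbit is the least $r$ such that the points where it has at most $r$ prime factors are Zariski dense in the orbit. This number is finite in great generality \cite{BGS,SGS}. For Zariski dense subgroups of simply connected simple groups, an irreducible polynomial with no local obstruction is expected to have saturation number one.

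We prove this, with an asymptotic formula, for binary quadratic forms and all finitely generated subgroups of the first kind in Bianchi groups. Let $K\subset\C$ be an imaginary quadratic field, of any class number, with ring of integers $\oo$, and put $G=\SL_2(\oo)$. Let $Q$ be a binary quadratic form with coefficients in $\oo$ that is irreducible over $K$. Then $|Q(v)|^2$ is an irreducible quartic form on $\oo^2\cong\Z^4$. We say that $Q(v)$ is prime if it generates a prime ideal. For $\mc A\subset\oo^2$ and $\Omega\subset\C^2$ we put
\[
\pi(\mc A,\Omega)=\#\{v\in\mc A\cap\Omega: Q(v)\text{ is prime}\}.
\]
An orbit $\mc A=\Gamma v_0$ of a subgroup $\Gamma\subset G$ is \emph{unobstructed} if for every non-zero ideal $\mf m$ there is $v\in\mc A$ with $Q(v)$ coprime to $\mf m$. In that case the coefficients of $Q$ generate $\oo$, and $v_0$ is \emph{unimodular}, meaning that its coordinates generate $\oo$. In this introduction $\Omega$ is a non-empty bounded open set whose boundary has measure zero.

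\subsection{Primes in orbits}

For congruence subgroups the problem is classical, since their orbits are described by residue classes.

\begin{thmalph}[Hecke \cite{He}; see also \cite{Mi}]\label{thmA}
If $\mc A$ is an unobstructed orbit of a congruence subgroup of $G$, then $\pi(\mc A,X\Omega)\asymp X^4/\log X$ for large $X$.
\end{thmalph}

The congruence kernel of $G$ is infinite \cite{Se}, and membership in an orbit of a general subgroup of finite index cannot be detected by Hecke characters. Given an orbit $\mc A$, let $\mc A^c$ be the set of unimodular vectors that are congruent, modulo every non-zero ideal, to some vector of $\mc A$. Our first result says that $\mc A$ contains its fair share of the prime points of $\mc A^c$.

\begin{thmalph}[See Theorems \ref{finiteindex} and \ref{firstkind}]\label{thmB}
Let $\Gamma\subset G$ be a finitely generated subgroup with limit set $\mathbb P^1(\C)$, and let $\mc A$ be an unobstructed orbit of $\Gamma$. Then $\mc A$ has a relative density $\kappa>0$ in $\mc A^c$, and
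\[
\pi(\mc A,X\Omega)\sim\kappa\,\pi(\mc A^c,X\Omega)\asymp\frac{X^4}{\log X}\qquad(X\to\infty).
\]
The points $v\in\mc A$ for which $|Q(v)|^2$ is a rational prime are Zariski dense in affine $4$-space over $\Q$.
\end{thmalph}

Every subgroup of finite index satisfies the hypothesis. So do the virtual fibre subgroups, which have infinite index and exist in every Bianchi group \cite{Ag08}. We do not treat groups whose limit set is a proper subset of the sphere, and we give no rate of convergence.

Our second application concerns cuspidal cohomology classes, for example the modular symbols of a Bianchi newform with rational Hecke eigenvalues. Let $\Gamma$ have finite index in $G$, and let $\varphi\colon\Gamma\to\Z$ be a surjective homomorphism that vanishes on unipotent elements. It defines a function on $\Gamma v_0$ by $\varphi(\gamma v_0)=\varphi(\gamma)$.

\begin{thmalph}[See Theorem \ref{symbols}]\label{thmC}
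Let $v$ run over the prime points in $X\Omega$ of an unobstructed orbit $\Gamma v_0$, and let $X\to\infty$. Then $\varphi(v)$ is equidistributed modulo $\ell$ for all but finitely many primes $\ell$, and $\alpha\varphi(v)$ is equidistributed modulo $1$ for every irrational $\alpha$.
\end{thmalph}

\subsection{Cancellation over primes}

Both applications follow from the next theorem. Write $G(\mf m)$ for the principal congruence subgroup of level $\mf m$.

\begin{thmalph}[See Theorem \ref{main}]\label{thmD}
Let $(\rho,V)$ be a finite-dimensional unitary representation of $G$ in which no non-zero vector is fixed by any $G(\mf m)$. Let $f$ be a $V$-valued function on the unimodular vectors with $f(\gamma v)=\rho(\gamma)f(v)$ for all $\gamma\in G$. If the coefficients of $Q$ generate $\oo$, then
\[
\sum_{\substack{v\in\oo^2\cap X\Omega\\ Q(v)\ \mathrm{prime}}}f(v)=o\Big(\frac{X^4}{\log X}\Big).
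\]
\end{thmalph}

To prove it we must sum $f$ over the sublattices $B\Lambda\subset\oo^2$ on which $Q$ is divisible by a given ideal. We cut such a lattice into thin cells. Each cell is the image of a small convex set under a matrix $B\gamma$ with $\gamma\in G$. By equivariance, the size of the sum over the cell is controlled by the coset $GB\gamma$ alone. We show that the sum is small for almost all cosets of integral matrices with determinant of the given size, using only cancellation of $f$ in residue classes. We then show that the cosets $GB\gamma$ do not repeat too often. This step uses the irreducibility of $Q$.

\subsection{Comparison to earlier work}

On orbits of Kleinian groups the affine sieve gives almost-primes, and upper bounds of the expected order for primes; see Kontorovich--Oh \cite{KO} and Mohammadi--Oh \cite{MO}. Primes have been found for polynomials whose values repeat very often on the orbit, such as linear forms \cite{BK10} and curvatures in circle packings \cite{FSZ}. In our problem about $X^4$ points give values of norm about $X^4$, so there is no such multiplicity to use.

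The closest problem in the literature is that of $c^2+d^2$ on orbits of subgroups of $\SL_2(\Z)$, studied by Kontorovich \cite{Ko}. For thin groups with critical exponent near one, Hong--Kontorovich \cite{HK} obtain values with at most seven prime factors, and Bourgain--Kontorovich \cite{BK15} obtain four. As observed in \cite{Ko}, two prime factors can be had on a sparse subset of the orbit if the group contains a unipotent element. Theorem \ref{thmD} is also related to the theorem of Friedlander and Iwaniec \cite[Theorem 2]{FI98} on the Jacobi symbol $(b/a)$ at primes $a^2+b^2$. Their proof uses a multiplicative law for the symbol, which a general $f$ does not have.

Several ingredients of our proof come from earlier work. The sieve in \S\ref{sievesec}, with its exponents $1/2$ and $1/3$, is that of Duke, Friedlander and Iwaniec \cite{DFI}; a version for number fields appears in \cite{GS}. Passing to short sums, and then separating a moment from a count of coincidences, follows Burgess \cite{Bu}. Our count of coincidences plays the part of the lattice point counts of Sarnak--Xue \cite{SX} and Grimmelt--Merikoski \cite{GM}. The smoothing in \S\ref{apsec} is standard in lattice point counting; see \cite{GN}.

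\subsection{A guide to the paper}

Section \ref{prelim} contains the geometry of numbers that we need. Sections \ref{apsec}, \ref{rootsec} and \ref{sievesec} estimate sums of $f$ over residue classes, sublattices and primes, in that order. The main step is Proposition \ref{key}. The applications are in \S\S\ref{finitesec}--\ref{symbolsec}. Appendix \ref{gapsec} proves the spectral gap used in \S\ref{apsec}.

\section{Preliminaries}\label{prelim}

From now on the coefficients of $Q$ generate $\oo$. Ideals are non-zero, $\N\mf d$ is the norm of $\mf d$, and $\omega(\mf d)$ is its number of distinct prime factors. We write $|v|$ for the Hermitian norm on $\C^2$ and $\|M\|$ for the Hilbert--Schmidt norm of a $2\times2$ matrix, so that $\|M^{-1}\|=\|M\|/|\det M|$. We put $e(\alpha)=e^{2\pi i\alpha}$. Implied constants may depend on $K$, $Q$, $\rho$ and $\Omega$.

The group $\oo^\times$ is finite, and two proportional unimodular vectors differ by a unit. The group $G$ is transitive on unimodular vectors. By the divisor bound, $G$ has at most $R^{4+o(1)}$ elements of norm at most $R$.

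\subsection{Reduction of matrices}

\begin{lemma}\label{reduce}
\begin{enumerate}
\item Let $L\subset\C^2$ be an $\oo$-stable lattice with a shortest non-zero vector $p$. There is $p'\in L\setminus\C p$ with $|p||p'|\ll\covol(L)^{1/2}$, and $\oo p+\oo p'$ has index $O(1)$ in $L$.
\item Let $M\in\mathrm{GL}_2(\C)$, and let $\lambda$ be the length of a shortest non-zero vector of $M\oo^2$. There is $\gamma\in G$ with $\|M\gamma\|\ll|\det M|/\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $p'$ be a shortest vector outside $\C p$, and let $\lambda_1\le\dots\le\lambda_4$ be the successive minima of $L$. Since $L\cap\C p$ has rank two, $|p'|\le\lambda_3$. Minkowski's second theorem gives $|p|^2|p'|^2\le\lambda_1\lambda_2\lambda_3\lambda_4\ll\covol(L)$. The covolume of $\oo p+\oo p'$ is $O(|p|^2|p'|^2)$, which bounds the index.

(2) Apply (1) to $M\oo^2$. The matrix with columns $p,p'$ has norm $O(|\det M|/\lambda)$. It equals $MA$ with $A\in M_2(\oo)$ and $0<|\det A|\ll1$. A coset $GA$ is determined by $\det A$ and the lattice spanned by the rows of $A$. So $A=\gamma A_0$, with $\gamma\in G$ and $A_0$ in a fixed finite set. Then $M\gamma=(MA)A_0^{-1}$ has the required norm.
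\end{proof}

\begin{lemma}\label{cosets}
Let $D,Y\ge1$. There are $O(D^2)$ cosets $GM$ with $M\in M_2(\oo)$ and $0<|\det M|^2\le D$. All but $O(D^2Y^{-4})$ of them contain a matrix of norm $O(YD^{1/4})$.
\end{lemma}

\begin{proof}
We claim that $O(\lambda^4D)$ of these cosets have a row lattice containing a non-zero vector of length at most $\lambda$. By Lemma \ref{reduce}(1), such a lattice contains with bounded index a lattice $\oo p+\oo p'$ with $|p|\le\lambda$ and $0<|\det(p,p')|^2\ll D$. There are $O(\lambda^4)$ choices of $p$. Let $\mf c$ be the ideal generated by the coordinates of $p$. The map $\oo^2/\oo p\to\mf c$ given by $p'\mapsto\det(p,p')$ has kernel $\mf c^{-1}p/\oo p$, of order $\N\mf c$. The ideal $\mf c$ has $O(D/\N\mf c)$ non-zero elements of norm $O(D)$. So there are $O(D)$ choices of $p'$ modulo $\oo p$. Each $\oo p+\oo p'$ has $O(1)$ overlattices of bounded index, and each lattice is the row lattice of at most $|\oo^\times|$ cosets. This proves the claim.

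The first assertion follows from Minkowski's theorem and the claim with $\lambda\asymp D^{1/4}$. The second follows from the claim with $\lambda=D^{1/4}/Y$ and the transpose of Lemma \ref{reduce}(2).
\end{proof}

\subsection{Roots of $Q$}

Write $Q(v)=av_1^2+bv_1v_2+cv_2^2$ and put
\[
J=\begin{pmatrix}-b&-2c\\2a&b\end{pmatrix},\qquad\text{so that}\qquad \det(v,Jv)=2Q(v).
\]
The matrix $J^2$ is the scalar $b^2-4ac$, and $E=K[J]$ is a quadratic field extension of $K$.

\begin{defn}
A \emph{root modulo $\mf d$} is a lattice $L=\oo v+\mf d\oo^2$, where $v$ is unimodular and $Q(v)\in\mf d$.
\end{defn}

If we complete $v$ to a basis $v,v'$ of $\oo^2$, then
\begin{equation}\label{rootbasis}
L=\oo v\oplus\mf dv'=\{w\in\oo^2:\det(v,w)\in\mf d\}.
\end{equation}
Thus $L$ has index $\N\mf d$, and we have $Q(L)\subset\mf d$ and $JL\subset L$. Each unimodular $w$ with $Q(w)\in\mf d$ lies in exactly one root modulo $\mf d$. Distinct roots give distinct zeros of $Q$ in $\mathbb P^1(\oo/\mf d)$. Since $Q$ has non-zero discriminant, Hensel's lemma shows that there are $O(2^{\omega(\mf d)})$ of them. Finally, $Q$ has no non-trivial zero in $K^2$, so
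\begin{equation}\label{noshort}
|w|^4\gg|Q(w)|^2\ge\N\mf d\qquad(0\ne w\in L).
\end{equation}

\begin{lemma}\label{types}
There is a finite set of pairs $(\Lambda,J')$, with $\Lambda\subset K^2$ an $\oo$-lattice containing $\oo^2$ and $J'\in M_2(K)$, with the following property. For each root $L$ modulo an ideal $\mf d$, there are one of these pairs and a matrix $B\in M_2(\oo)$ such that
\[
L=B\Lambda,\qquad B^{-1}JB=J',\qquad \|B\|\ll\N\mf d^{1/4},\qquad |\det B|^2\asymp\N\mf d.
\]
The ideal $\mf d$ is determined by $\Lambda$ and $\det B$. For $0\neq u\in\Lambda$, the ideal $Q(Bu)\mf d^{-1}$ depends only on $(\Lambda,J')$ and $u$.
\end{lemma}

\begin{proof}
Let $B$ have as its columns the vectors $p,p'$ of Lemma \ref{reduce}(1). By \eqref{noshort}, both have length $\asymp\N\mf d^{1/4}$. The lattice $\Lambda=B^{-1}L$ contains $\oo^2$ with bounded index. So $\Lambda$ lies in a finite set, and $|\det B|^2\asymp\N\mf d$. The matrix $J'=B^{-1}JB$ has bounded norm and preserves $\Lambda$, so it too lies in a finite set. Taking second exterior powers in \eqref{rootbasis} gives $\mf d=\det B\cdot\bigwedge^2\Lambda$. The last assertion follows from $2Q(Bu)=\det B\cdot\det(u,J'u)$.
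\end{proof}

We fix such a matrix $B$ for every root, and call $(\Lambda,J')$ the \emph{type} of the root.

\section{Sums over residue classes}\label{apsec}

The following hypothesis is in force through \S\ref{sievesec}.

\begin{assumption}\label{hyp}
$(\rho,V)$ is a finite-dimensional unitary representation of $G$ with $V^{G(\mf m)}=0$ for all $\mf m$. The function $f\colon K^2\to V$ is supported on the unimodular vectors of $\oo^2$, has $\|f(v)\|\le1$, and satisfies $f(\gamma v)=\rho(\gamma)f(v)$ for all $\gamma\in G$.
\end{assumption}

\begin{prop}\label{ap}
There is $0<\delta<1$ such that
\[
\Big\|\sum_{v\in\mc C,\ v\equiv r\ (\mathrm{mod}\ \mf m)}f(v)\Big\|\ll X^{4-\delta},
\]
uniformly for $X\ge1$, ideals $\mf m$, vectors $r\in\oo^2$, and convex subsets $\mc C$ of the ball $|v|\le X$.
\end{prop}

\begin{proof}
We may assume that $X$ is large. An element $g\in\SL_2(\C)$ with first column $v$ has second column $tv+(-\bar v_2,\bar v_1)/|v|^2$ for a unique $t=t(g)\in\C$. In these coordinates $dv\,dt$ is a Haar measure. Fix a compactly supported Lipschitz function $\psi\ge0$ on $\C$ with $\sum_{a\in\oo}\psi(t+a)=1$. Put $\mc C'=\{v\in\mc C:|v|\ge1\}$ and $h(g)=1_{\mc C'}(v)\psi(t)$.

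Let $\tau$ be the tensor product of $\rho$ with the permutation representation of $G$ on $(\oo/\mf m)^2$. Let $e_1$ be the first basis vector of $\oo^2$. For a unit vector $y\in V$, put $\xi=f(e_1)\otimes 1_{e_1}$ and $\xi'=y\otimes 1_r$. As $\gamma\in G$ runs over the matrices with a given first column, $t(\gamma)$ runs over a coset of $\oo$. Hence the inner product of our sum with $y$ is
\[
\sum_{\gamma\in G}h(\gamma)\langle\tau(\gamma)\xi,\xi'\rangle.
\]

Let $\Pi$ be the representation of $\SL_2(\C)$ induced from $\tau$. It acts by right translation on the functions $F$ with $F(\gamma g)=\tau(\gamma)F(g)$ that are square integrable modulo $G$. Let $\mc U$ be the ball of small radius $\epsilon\ge1/X$ about the identity. Let $F_\xi$ be the function that equals $\vol(\mc U)^{-1}\tau(\gamma)\xi$ on each $\gamma\,\mc U$ and vanishes elsewhere. Then $\|F_\xi\|\ll\epsilon^{-3}$. Unfolding gives
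\[
\langle\Pi(h)F_\xi,F_{\xi'}\rangle=\sum_{\gamma\in G}h_\epsilon(\gamma)\langle\tau(\gamma)\xi,\xi'\rangle,
\]
where $h_\epsilon(\gamma)$ is the average of $h(u^{-1}\gamma u')$ over $u,u'\in\mc U$. The support of $h$ has volume $O(X^4)$. Applying Proposition \ref{gap} to the sets $\{h>s\}$, $0<s<1$, shows that the left side is $O(\epsilon^{-6}X^{4-4\theta})$. Here $\theta$ and the implied constant do not depend on $\mf m$.

It remains to compare $h_\epsilon$ with $h$. On the support of $h$ we have $\|g\|\ll|v|$. So multiplying such a $g$ on both sides by elements within $O(\epsilon)$ of the identity changes $v$ by $O(\epsilon X)$ and $t$ by $O(\epsilon)$. Thus only the $O(X^4)$ elements $\gamma$ with $|\gamma e_1|\ll X$ and $|t(\gamma)|\ll1$ contribute to either sum. For these, $h_\epsilon(\gamma)-h(\gamma)=O(\epsilon)$ unless $\gamma e_1$ is within $O(\epsilon X)$ of the boundary of $\mc C'$. There are $O(\epsilon X^4)$ such exceptions, because $\mc C$ is convex. Our sum is therefore $O(\epsilon X^4+\epsilon^{-6}X^{4-4\theta})$. Take $\epsilon=X^{-\delta}$ with $\delta=\theta/2$.
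\end{proof}

\section{Sums over roots}\label{rootsec}

For $k\in\{1,2\}$ and a $k$-tuple $\mb M$ of matrices, put
\[
f_{\mb M}(u)=f(M_1u)\quad(k=1),\qquad f_{\mb M}(u)=f(M_1u)\otimes\overline{f(M_2u)}\in V\otimes\overline V\quad(k=2).
\]
Multiplying each $M_j$ on the left by its own element of $G$ changes $f_{\mb M}$ by a unitary operator that does not depend on $u$.

\begin{prop}\label{key}
Fix $k\in\{1,2\}$, $\varepsilon>0$, $C\ge1$ and a type $(\Lambda,J')$. There is $\eta>0$ with the following property. Let
\[
x^\varepsilon\le D\le x^{\frac1{k+1}-\varepsilon},\qquad U=C(x/D)^{1/4}.
\]
Let $\mc B$ be the set of matrices attached to the roots of this type modulo ideals of norm in $[D,2D)$. For each $\mb B\in\mc B^k$, let $\mc C_{\mb B}$ be a convex subset of the ball $|u|\le U$. Then
\[
\sum_{\mb B\in\mc B^k}\Big\|\sum_{u\in\Lambda\cap\mc C_{\mb B}}f_{\mb B}(u)\Big\|\ll_{\varepsilon,C} D^kU^4x^{-\eta}.
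\]
\end{prop}

We have $|\mc B|\le Dx^{o(1)}$, so this saves a power of $x$ over the trivial bound. The proof occupies the rest of the section. We may assume that $x$ is large. With $\delta$ as in Proposition \ref{ap}, set
\[
H=x^{\varepsilon\delta/2400},\qquad Y=H^9,\qquad t=H^{45},\qquad T=H^{51},\qquad R=U/T.
\]
Since $x/D\ge D^kx^{2\varepsilon}$ and $T^4\le x^\varepsilon$, we have
\begin{equation}\label{Rlarge}
R^4\ge D^kx^\varepsilon .
\end{equation}

Let $W$ be a sufficiently large constant multiple of $HT$. Tile $\C^2$ by half-open cubes of side $t$. For a lattice $\Lambda'$ in the finite set $\{\gamma^{-1}\Lambda:\gamma\in G\}$, define
\[
S_{\Lambda'}(\mb M)=\sum_{\square}\Big\|\sum_{w\in\Lambda'\cap\square}f_{\mb M}(w)\Big\|,
\]
where $\square$ runs over the $O((W/t)^4)$ cubes that meet the ball $|w|\le W$. This quantity is $O(W^4)$, and it depends only on the cosets $GM_j$. The boundary of a convex subset $\mc C$ of that ball meets $O((W/t)^3)$ cubes, so
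\begin{equation}\label{convexS}
\Big\|\sum_{w\in\Lambda'\cap\mc C}f_{\mb M}(w)\Big\|\le S_{\Lambda'}(\mb M)+O(W^3t).
\end{equation}

\subsection{Dissection into cells}

\begin{lemma}\label{dissect}
There is a set $\mc G\subset G$, whose elements have norm $O(H^2R)$, such that for every $\mb B\in\mc B^k$,
\[
\Big\|\sum_{u\in\Lambda\cap\mc C_{\mb B}}f_{\mb B}(u)\Big\|\ll\frac{U^4}H+H^4\sum_{\gamma\in\mc G}S_{\gamma^{-1}\Lambda}(\mb B\gamma).
\]
\end{lemma}

\begin{proof}
For $s\in\C$ put
\[
g_s=\begin{pmatrix}R&-Rs\\0&R^{-1}\end{pmatrix},\qquad \mc Z_s=\{u\in\C^2:|u_1-su_2|\le T/R,\ |u_2|\le U\}.
\]
Then $g_s\mc Z_s$ is the polydisc of radius $T$.

The points of $\Lambda\cap\mc C_{\mb B}$ with $|u_2|\le U/H$ contribute $O(U^4H^{-2})$. For each remaining point $u$, the set of $s$ with $u\in\mc Z_s$ is a disc of area $\pi U^2/(R^4|u_2|^2)$, and it lies in $|s|\le2H$. Hence
\[
1=\frac{R^4}\pi\int_{|s|\le2H}\frac{|u_2|^2}{U^2}\,1_{\mc Z_s}(u)\,ds,
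\]
where $ds$ is area. We insert this identity into the sum. The weight $|u_2|^2/U^2$ and the condition $|u_2|>U/H$ can be removed by partial summation in $|u_2|$, since the sets $|u_2|\le y$ are convex. This gives
\begin{equation}\label{integral}
\Big\|\sum_{u\in\Lambda\cap\mc C_{\mb B}}f_{\mb B}(u)\Big\|\ll\frac{U^4}{H^2}+R^4\int_{|s|\le2H}\ \max_{\mc C\subset\mc Z_s\ \mathrm{convex}}\Big\|\sum_{u\in\Lambda\cap\mc C}f_{\mb B}(u)\Big\|\,ds.
\end{equation}

The integrand is always $O(T^4)$. Indeed, if $\Lambda\cap\mc Z_s$ lies on a complex line through $0$, then $B_1u$ is unimodular for at most $|\oo^\times|$ of its points. Otherwise the lattice $g_s\Lambda$, which has covolume $\asymp1$, contains four $\R$-independent vectors of length $O(T)$. It then has $O(T^4)$ points in the polydisc.

Call $s$ \emph{bad} if $|g_sp|<1/H$ for some non-zero $p\in\oo^2$. This forces $0<|p_2|<R/H$ and $|s-p_1/p_2|<1/(RH|p_2|)$. For each $p_2$ there are $O(H^2|p_2|^2)$ values of $p_1$ compatible with $|s|\le2H$. The corresponding discs have total area $O(R^{-2})$. So the bad $s$ have area $O(H^{-2})$, and they contribute $O(U^4H^{-2})$ to \eqref{integral}.

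For every other $s$, Lemma \ref{reduce}(2) gives $\gamma_s\in G$ with $\|g_s\gamma_s\|\ll H$. We take the first such element in a fixed enumeration of $G$, and let $\mc G$ be the set of all $\gamma_s$. Then $\|\gamma_s\|\ll H^2R$, and $\gamma_s^{-1}\mc Z_s$ lies in the ball of radius $W$. Substituting $u=\gamma_sw$ and using \eqref{convexS}, we bound the integrand by
\[
S_{\gamma_s^{-1}\Lambda}(\mb B\gamma_s)+O(W^3t).
\]
The second term contributes $O(R^4H^2W^3t)=O(U^4H^5t/T)=O(U^4/H)$.

If $\gamma_s=\gamma_{s'}$, then $\|g_sg_{s'}^{-1}\|\ll H^2$. The upper right entry of $g_sg_{s'}^{-1}$ is $R^2(s'-s)$. So each $\gamma\in\mc G$ arises from a set of $s$ of area $O(H^4R^{-4})$. The lemma follows.
\end{proof}

\subsection{A mean square over all cosets}

\begin{lemma}\label{meansquare}
Let $\mb M$ run over the $k$-tuples of cosets $GM_j$ with $M_j\in M_2(\oo)$ and $0<|\det M_j|^2\ll D$. Then
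\[
\sum_{\mb M}S_{\Lambda'}(\mb M)^2\ll D^{2k}W^8H^{-36}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{cosets}, all but $O(D^{2k}Y^{-4})$ of the tuples are represented by matrices of norm at most $Z$, where $Z\asymp YD^{1/4}$. The exceptional tuples contribute $O(D^{2k}W^8H^{-36})$. For the others, we extend the sum to all $k$-tuples of matrices in $M_2(\oo)$ of norm at most $Z$. For each cube,
\[
\sum_{\mb M}\Big\|\sum_{w\in\Lambda'\cap\square}f_{\mb M}(w)\Big\|^2\le\sum_{w,w'\in\Lambda'\cap\square}|\Delta(w,w')|^k,
\]
where
\[
\Delta(w,w')=\sum_{M\in M_2(\oo),\ \|M\|\le Z}\langle f(Mw),f(Mw')\rangle.
\]
Trivially $\Delta(w,w')\ll Z^8$. If $w$ and $w'$ are linearly dependent, then $\Delta(w,w')=0$ unless $w'\in\oo^\times w$. These pairs contribute $O(t^4Z^{8k})$.

Suppose that $w$ and $w'$ are independent. Fix the value $Mw=u\in\oo^2$; there are $O((ZW)^4)$ choices. The map $M\mapsto Mw'$ is an affine bijection from $\{M\in M_2(\C):Mw=u\}$ to $\C^2$. It sends the matrices of norm at most $Z$ to a convex subset of a ball of radius $O(ZW)$ about $0$. It sends the integral matrices, if there are any, onto a coset of $\mf b\oplus\mf b$. Here $\mf b$ is the non-zero fractional ideal
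\[
\mf b=\{rw': r\text{ a row vector over }\oo\text{ with }rw=0\}.
\]
The integral points of that coset form either the empty set or a residue class modulo $\mf b\cap\oo$. Proposition \ref{ap} therefore bounds the sum of $f(Mw')$ by $O((ZW)^{4-\delta})$. Hence $\Delta(w,w')\ll Z^{8-\delta}W^8$.

The Cauchy--Schwarz inequality over the cubes now gives
\[
\sum_{\mb M}S_{\Lambda'}(\mb M)^2\ll W^8Z^{8k}\big(t^{-4}+W^8Z^{-\delta}\big).
\]
We have $Z^{8k}\ll H^{144}D^{2k}$, $t^{-4}=H^{-180}$ and $W^8\ll H^{416}$. Also $Z^\delta\gg x^{\varepsilon\delta/4}=H^{600}$. The lemma follows.
\end{proof}

\subsection{Coincidences among the cosets}

Divide $\mc B$ into $x^{o(1)}$ subsets, each containing at most one root modulo any given ideal. Let $\mc B_1,\dots,\mc B_k$ be any of these subsets. Fix $\Lambda'$, and put $\mc G'=\{\gamma\in\mc G:\gamma^{-1}\Lambda=\Lambda'\}$. For a $k$-tuple $\mb M$ of cosets, let $n(\mb M)$ be the number of $(\mb B,\gamma)\in\prod_j\mc B_j\times\mc G'$ such that $GB_j\gamma=GM_j$ for all $j$.

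\begin{lemma}\label{collide}
We have $\sum_{\mb M}n(\mb M)^2\le H^{16}R^8x^{o(1)}$.
\end{lemma}

\begin{proof}
We count the pairs $(\mb B,\gamma)$, $(\mb B',\gamma')$ such that $B_j'\gamma'=h_jB_j\gamma$ with $h_j\in G$ for every $j$. Taking determinants and using Lemma \ref{types}, we see that $B_j$ and $B_j'$ belong to the same ideal $\mf d_j$. Hence $\mb B'=\mb B$.

Put $g=\gamma'\gamma^{-1}$. Then $g\Lambda=\Lambda$, so $h_j=B_jgB_j^{-1}$ preserves the root $B_j\Lambda$. The matrix $J$ preserves it too. In the basis of \eqref{rootbasis}, both $h_j$ and $J$ are therefore upper triangular modulo $\mf d_j$. So $h_jJ-Jh_j$ is strictly upper triangular modulo $\mf d_j$, and
\[
d(g):=\det(gJ'-J'g)=\det(h_jJ-Jh_j)\in\mf d_j\qquad(1\le j\le k).
\]

If $d(g)\ne0$, then $d(g)$ is an element of $\oo$ of size $x^{O(1)}$. The divisor bound leaves $x^{o(1)}$ choices for the ideals $\mf d_j$, and hence for $\mb B$. These pairs number at most $|\mc G|^2x^{o(1)}$.

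Suppose that $d(g)=0$. Since $J'^2$ is scalar, $gJ'-J'g$ anticommutes with $J'$. Its kernel is thus a non-zero $J'$-stable subspace of $K^2$. As $Q$ is irreducible, $J'$ has no eigenvector over $K$, so the kernel is $K^2$. Hence $g$ commutes with $J'$, and it is a unit of the quartic field $K[J']\cong E$. All its conjugates have size $x^{O(1)}$, so Dirichlet's unit theorem leaves $O(\log x)$ choices of $g$. These pairs number at most $|\mc G|D^kx^{o(1)}$.

Finally $|\mc G|\le H^8R^4x^{o(1)}$, and $D^k\le R^4$ by \eqref{Rlarge}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
By the Cauchy--Schwarz inequality and Lemmas \ref{meansquare} and \ref{collide},
\[
\sum_{\mb M}n(\mb M)S_{\Lambda'}(\mb M)\le H^8R^4\cdot D^kW^4H^{-18}x^{o(1)}\le D^kU^4H^{-6}x^{o(1)}.
\]
Sum this over $\Lambda'$ and over the subsets $\mc B_j$, and apply Lemma \ref{dissect}. The sum in the proposition is at most $D^kU^4H^{-1}x^{o(1)}$.
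\end{proof}

\section{Sums over primes}\label{sievesec}

\begin{thm}\label{main}
Let $f$ satisfy Assumption \ref{hyp}, and let $\Omega\subset\C^2$ be a bounded set whose boundary has measure zero. Then the sum of $f(v)$ over the $v\in\oo^2\cap X\Omega$ with $Q(v)$ prime is $o(X^4/\log X)$.
\end{thm}

Put $x=X^4$. Let $\Phi_z(\mf n)$ be $1$ if every prime factor of $\mf n$ has norm at least $z$, and $0$ otherwise.

\subsection{Sifting the small primes}

Let $g(\mf e)$ be the proportion of $v\in(\oo/\mf e)^2$ with $Q(v)=0$. This function is multiplicative. For a prime $\mf q$,
\[
g(\mf q)=\frac{1+\nu(\mf q)(\N\mf q-1)}{\N\mf q^2}<\min\Big(1,\frac2{\N\mf q}\Big),
\]
where $\nu(\mf q)\le2$ is the number of zeros of $Q$ in $\mathbb P^1(\oo/\mf q)$. For almost all $\mf q$, the number $\nu(\mf q)$ is $2$ or $0$ according as $\mf q$ splits in $E$ or not. Hence
\[
\mc V(z):=\prod_{\N\mf q<z}(1-g(\mf q))\asymp\frac1{\log z}.
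\]

Fix a small $\varepsilon$ with $0<\varepsilon<1/20$, and put $z=x^{\varepsilon^2}$. We use the fundamental lemma of the sieve (\cite[Lemma 6.8]{FI10}; for ideals see \cite{Co}). It gives weights $\lambda^\pm_{\mf e}\in[-1,1]$, supported on squarefree ideals of norm at most $x^\varepsilon$ whose prime factors have norm below $z$, with the following properties. The functions $\Theta^\pm(\mf n)=\sum_{\mf e\mid\mf n}\lambda^\pm_{\mf e}$ satisfy $\Theta^-\le\Phi_z\le\Theta^+$, and
\[
\sum_{\mf e}\lambda^\pm_{\mf e}g(\mf e)=\big(1+O(e^{-1/\varepsilon})\big)\mc V(z).
\]
The implied constant depends only on $K$ and $Q$.

\begin{lemma}\label{fund}
Let $\Omega$ be a cube. Let $L$ be either $\oo^2$ or a root modulo a prime of norm between $z$ and $x^{1/2}$. Then, uniformly in $L$,
\[
\sum_{0\ne v\in L\cap X\Omega}\Theta^\pm(Q(v))=\big(1+O(e^{-1/\varepsilon})+o(1)\big)\,\mc V(z)\,\frac{\vol(X\Omega)}{\covol(L)}.
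\]
\end{lemma}

\begin{proof}
Put $U=X[\oo^2:L]^{-1/4}$, so that $U\ge x^{1/8}$. By Lemma \ref{types}, $L$ has a fundamental domain of diameter $O(X/U)$. Let $\mf e$ be in the support of the weights, and put $m=\N\mf e$. Each of the $m^4$ cosets of $mL$ in $L$ has $m^{-4}\vol(X\Omega)/\covol(L)+O((U/m)^3)$ points in $X\Omega$. The natural map $L/\mf eL\to(\oo/\mf e)^2$ is bijective, so $\mf e$ divides $Q$ on a proportion $g(\mf e)$ of these cosets. The total error, summed over $\mf e$, is $O(x^{2\varepsilon}U^3)=o(U^4/\log x)$.
\end{proof}

\subsection{Linear and bilinear sums}

Suppose now that $\Omega$ is a cube on whose closure $Q$ does not vanish. Put
\[
c(\mf n)=\sum_{v\in\oo^2\cap X\Omega,\ Q(v)\oo=\mf n}f(v).
\]
This is supported on $\N\mf n\asymp x$. By \eqref{noshort}, each root modulo such an $\mf n$ has $O(1)$ points in $X\Omega$. Thus
\begin{equation}\label{cbound}
\|c(\mf n)\|\ll2^{\omega(\mf n)}.
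\end{equation}

\begin{lemma}\label{typeI-II}
For every $\varepsilon>0$ there is $\eta>0$ such that
\begin{equation}\label{typeI}
\sum_{\N\mf d\le x^{1/2-\varepsilon}}\Big\|\sum_{\mf k}c(\mf{dk})\Big\|\ll_\varepsilon x^{1-\eta}
\end{equation}
and, for all complex numbers $a_{\mf k},b_{\mf d}$ of absolute value at most $1$,
\begin{equation}\label{typeII}
\Big\|\sum_{x^\varepsilon\le\N\mf d\le x^{1/3-\varepsilon}}\ \sum_{\mf k}a_{\mf k}b_{\mf d}\,c(\mf{dk})\Big\|\ll_\varepsilon x^{1-\eta}.
\end{equation}
\end{lemma}

\begin{proof}
The inner sum in \eqref{typeI} is the sum of $f$ over $L\cap X\Omega$, summed over the roots $L$ modulo $\mf d$. Put $\varepsilon'=\min(\varepsilon,\delta/16)$. Each root is a union of $\N\mf d$ residue classes modulo $\mf d$. By Proposition \ref{ap}, the ideals of norm below $x^{\varepsilon'}$ contribute at most $x^{1-\delta/4+2\varepsilon'+o(1)}$. We divide the remaining roots by type and into dyadic ranges of $\N\mf d$. Then we apply Proposition \ref{key} with $k=1$, with $\varepsilon'$ in place of $\varepsilon$, and with $\mc C_B=B^{-1}X\Omega$. This set lies in the ball of radius $U$ if $C$ is large enough. Since $DU^4\asymp x$, this proves \eqref{typeI}.

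For \eqref{typeII}, again fix a type and a range $D\le\N\mf d<2D$. By the last assertion of Lemma \ref{types}, the corresponding part of the sum has the form
\[
\sum_{u\in\Lambda,\ |u|\le U}a(u)\sum_{B\in\mc B,\ Bu\in X\Omega}b(B)f(Bu),\qquad |a(u)|,\ |b(B)|\le1.
\]
By the Cauchy--Schwarz inequality, the square of its norm is
\[
\ll U^4\sum_{\mb B\in\mc B^2}\Big|\sum_{u\in\Lambda\cap\mc C_{\mb B}}\langle f(B_1u),f(B_2u)\rangle\Big|,\qquad\mc C_{\mb B}=B_1^{-1}X\Omega\cap B_2^{-1}X\Omega.
\]
The inner product is a fixed linear functional of $f_{\mb B}(u)$. Proposition \ref{key} with $k=2$ bounds the expression by $O(D^2U^8x^{-\eta})=O(x^{2-\eta})$. This proves \eqref{typeII}, after decreasing $\eta$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We first reduce to a cube. The set $\Omega$ is a finite disjoint union of half-open cubes on whose closures $Q$ does not vanish, together with a set covered by finitely many cubes of arbitrarily small total volume $\alpha$. Apply Lemma \ref{fund} to the latter cubes, with $L=\oo^2$ and a fixed $\varepsilon$. Their dilates contain $O(\alpha x/\log x)$ points with $Q(v)$ prime of norm at least $z$, once $x$ is large. There are only $O(zX^2)$ points with $|Q(v)|^2<z$. So we may assume that $\Omega$ is a cube as in the previous subsection, and we must bound $\sum_{\mf p}c(\mf p)$.

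Let $\varepsilon$ be small, and let $x$ be large in terms of $\varepsilon$. Put $y=x^{1/3-\varepsilon}$ and $z=x^{\varepsilon^2}$. Let $\mc M$ consist of $\oo$ and the primes of norm in $[y,x^{1/2-2\varepsilon}]$. With $\mu$ the M\"obius function, define
\[
w(\mf n)=\sum_{\mf m\in\mc M,\ \mf m\mid\mf n}\mu(\mf m)\,\Phi_y(\mf n\mf m^{-1}).
\]
For $\N\mf n\asymp x$ this function is bounded and equals $1$ on primes. It vanishes on composite ideals, with two kinds of exceptions. These are the products of two primes of norm greater than $x^{1/2-2\varepsilon}$, and the products of three primes of norm at least $y$. By the prime ideal theorem there are $O(\varepsilon x/\log x)$ such products. In view of \eqref{cbound},
\begin{equation}\label{start}
\sum_{\mf p}c(\mf p)=\sum_{\mf m\in\mc M}\mu(\mf m)\sum_{\mf k}\Phi_y(\mf k)c(\mf{mk})+O\Big(\frac{\varepsilon x}{\log x}\Big).
\end{equation}

Number the primes in order of non-decreasing norm. For $\mf l\ne\oo$, let $i(\mf l)$ be the least index of a prime factor of $\mf l$. Buchstab's identity writes the double sum in \eqref{start} as $\Sigma_1-\Sigma_2$, where
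\begin{align*}
\Sigma_1&=\sum_{\mf m\in\mc M}\mu(\mf m)\sum_{\mf k}\Phi_z(\mf k)c(\mf{mk}),\\
\Sigma_2&=\sum_{z\le\N\mf q<y}\ \sum_{\mf m\in\mc M}\mu(\mf m)\sum_{i(\mf l)\ge i(\mf q)}c(\mf{qml}).
\end{align*}
Here $\mf q$ is prime. The ideal $\mf l=\oo$ does not occur, since $\N(\mf{qm})=o(x)$.

All the indices that occur in $\Sigma_2$ are at most some integer $I\ll x$. We detect the inequality by
\[
1_{i(\mf l)\ge i(\mf q)}=\int_0^1e\big(\beta(i(\mf l)-i(\mf q))\big)\sum_{j=0}^Ie(-\beta j)\,d\beta.
\]
The sum over $j$ has $L^1$ norm $O(\log x)$. An ideal of norm $O(x)$ has at most four divisors in $\mc M$. So for each $\beta$, grouping $\mf{ml}$ into one variable gives a bilinear sum with bounded coefficients. By \eqref{typeII}, with $\varepsilon^2$ in place of $\varepsilon$, we have $\Sigma_2=o(x/\log x)$.

In $\Sigma_1$ we replace $\Phi_z$ by $\Theta^+$. The products $\mf{me}$ that appear are distinct and have norm at most $x^{1/2-\varepsilon}$. So the resulting sum is $o(x/\log x)$ by \eqref{typeI}. The functions $\Theta^\pm$ take the same values at $\mf k$ and at $\mf{mk}$. Hence the error made in the replacement is at most
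\[
\sum_{\mf m\in\mc M}\ \sum_{L\text{ root mod }\mf m}\ \sum_{v\in L\cap X\Omega}(\Theta^+-\Theta^-)(Q(v))\ll e^{-1/\varepsilon}\frac x{\log z}\sum_{\mf m\in\mc M}\frac1{\N\mf m},
\]
by Lemma \ref{fund}. The last sum is $O(1)$. Altogether
\[
\limsup_{x\to\infty}\frac{\log x}x\Big\|\sum_{\mf p}c(\mf p)\Big\|\ll\varepsilon+\varepsilon^{-2}e^{-1/\varepsilon},
\]
with an implied constant independent of $\varepsilon$. Letting $\varepsilon\to0$ completes the proof. \qed

\section{Deducing the case of finite index}\label{finitesec}

In the rest of the paper $\Omega$ is a non-empty bounded open set whose boundary has measure zero. If $Q(v)$ is prime then $v$ is unimodular, because $Q(v)$ lies in the square of the ideal generated by the coordinates of $v$.

We use Hecke's equidistribution theorem \cite{He,Mi} in the following form. Let $\mf a$ be a fractional ideal of the totally complex quartic field $E$, let $m\ge1$, and let $\alpha_0\in\mf a$ with $\alpha_0\mf a^{-1}$ coprime to $m$. Let $\Omega'\subset E\otimes_\Q\R$ be non-empty, bounded and open. Then for large $X$ there are $\gg X^4/\log X$ elements $\alpha\in(\alpha_0+m\mf a)\cap X\Omega'$ for which $\alpha\mf a^{-1}$ is prime.

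\begin{thm}\label{finiteindex}
The conclusions of Theorem \ref{thmB} hold when $\Gamma$ has finite index in $G$.
\end{thm}

\begin{proof}
Write $\mc A=\Gamma v_0$, and let $\Gamma_0\subset\Gamma$ be a normal subgroup of finite index in $G$. Choose $\mf m_0$ so that $\Gamma_0^c=\Gamma_0G(\mf m_0)$ is as small as possible. Then $\Gamma_0^c\subset\Gamma_0G(\mf m)$ for every $\mf m$, with equality when $\mf m\subset\mf m_0$.

The group $G(\mf m)$ is transitive on the unimodular vectors in any residue class modulo $\mf m$. It suffices to see this for the class of $e_1$. A matrix in $G$ whose first column lies in that class is upper unipotent modulo $\mf m$, and a column operation moves it into $G(\mf m)$. It follows that $\mc A^c=\Gamma_0^c\Gamma v_0$, and that $\mc A^c$ consists of the unimodular vectors in a union of residue classes modulo $\mf m_0$.

Let $P$ be the set of unimodular vectors. Let $V_0$ be the permutation representation of $G$ on the finite set $\Gamma_0\backslash P$, and let $p$ be the orthogonal projection onto its $\Gamma_0^c$-invariants. Since $\Gamma_0^c$ is normal, $p$ commutes with $G$. Put
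\[
V=(1-p)V_0,\qquad f(v)=(1-p)1_{\Gamma_0v}\quad(v\in P).
\]
A vector of $V$ fixed by some $G(\mf m)$ is fixed by $\Gamma_0G(\mf m)\supset\Gamma_0^c$, so it is zero. Thus Assumption \ref{hyp} holds.

The function $p1_{\mc A}$ is non-negative, non-zero, supported on $\mc A^c$, and invariant under $\Gamma_0^c\Gamma$. It therefore equals $\kappa1_{\mc A^c}$ for some $\kappa>0$. For $v\in P$ we obtain
\[
1_{\mc A}(v)=\kappa1_{\mc A^c}(v)+\langle f(v),1_{\mc A}\rangle.
\]
By Theorem \ref{main},
\[
\pi(\mc A,X\Omega)=\kappa\,\pi(\mc A^c,X\Omega)+o(X^4/\log X).
\]
Lemma \ref{fund} gives $\pi(\mc A^c,X\Omega)\ll X^4/\log X$, as in the proof of Theorem \ref{main}.

For the lower bound, write $Q(v)=a\,\N_{E/K}(\alpha(v))$, where $\alpha(v)=v_1-\vartheta v_2$ and $\vartheta\in E$. Let $\mf a$ be the fractional ideal of $E$ generated by $1$ and $\vartheta$. Gauss's lemma gives $a\,\N_{E/K}\mf a=\oo$, so
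\[
Q(v)\oo=\N_{E/K}\big(\alpha(v)\mf a^{-1}\big).
\]
The map $\alpha$ identifies $\C^2$ with $E\otimes_\Q\R$, and $\oo^2$ with a subgroup of finite index in $\mf a$. Choose $m\ge1$ with $m\mf a\subset\alpha(\mf m_0\oo^2)$. As $\mc A$ is unobstructed, there is $r\in\mc A$ with $Q(r)$ coprime to $m$. Hecke's theorem with $\alpha_0=\alpha(r)$ gives $\gg X^4/\log X$ vectors $v\in X\Omega$ with $v\equiv r\pmod{\mf m_0}$ and $\alpha(v)\mf a^{-1}$ prime.

The field $E$ has $O(X^2)$ primes of norm $O(X^4)$ and absolute degree greater than one. By the unit theorem, each equals $\alpha(v)\mf a^{-1}$ for $O(\log X)$ vectors $v\in X\Omega$. For all the other $v$ found above, $|Q(v)|^2$ is a rational prime, and so $v\in\mc A^c$. This proves the lower bound, and hence the asymptotic formula.

By Proposition \ref{ap}, the sum of $1_{\mc A}-\kappa1_{\mc A^c}$ over the ball of radius $X$ is $O(X^{4-\delta})$. So $\kappa$ is the relative density of $\mc A$ in $\mc A^c$.

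Finally, if $Q(v)$ is prime then so is $\alpha(v)\mf a^{-1}$. The count of primes of higher degree therefore shows that $|Q(v)|^2$ is a rational prime for $\gg X^4/\log X$ points of $\mc A\cap X\Omega$. A hypersurface contains only $O(X^3)$ points of $\Z^4\cap X\Omega$. This gives the Zariski density.
\end{proof}

\section{The case of infinite index}

We use the tameness theorem \cite{Ag04,CG} together with Canary's covering theorem \cite{Ca}; see \cite[\S4.1]{AFW}. They give the following dichotomy for a finitely generated subgroup of a torsion-free lattice in $\SL_2(\C)$. Either it is geometrically finite, or it contains with finite index a \emph{virtual fibre} $\Sigma$. This means that $\Sigma$ is the fundamental group of a hyperbolic surface of finite type, and is the kernel of a surjection $\Gamma_1\to\Z$, where $\Gamma_1$ has finite index in the lattice.

\begin{thm}\label{firstkind}
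Let $\Gamma\subset G$ be finitely generated, with limit set $\mathbb P^1(\C)$. Every orbit of $\Gamma$ on the unimodular vectors is also an orbit of a subgroup of finite index in $G$. Consequently Theorem \ref{thmB} holds for $\Gamma$.
\end{thm}

\begin{proof}
The group $G(3\oo)$ is torsion-free. The subgroup $\Gamma\cap G(3\oo)$ is finitely generated and has the same limit set as $\Gamma$. If it is geometrically finite, then it has finite covolume, since its convex core is the whole quotient. In that case $\Gamma$ has finite index in $G$.

Otherwise $\Gamma$ contains a virtual fibre $\Sigma=\ker(\Gamma_1\to\Z)$ with finite index. An orbit $\mc A$ of $\Gamma$ is a finite union of orbits $\Sigma v_i$. The stabiliser $N_i$ of $v_i$ in $\Gamma_1$ is isomorphic to $\Z^2$, so it is not contained in the surface group $\Sigma$. Hence $\Sigma N_i$ is a subgroup of finite index in $\Gamma_1$, and $\Sigma N_iv_i=\Sigma v_i$.

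The stabiliser of the set $\mc A$ in $G$ contains $\bigcap_i\Sigma N_i$, so it has finite index. It also contains $\Gamma$, so it is transitive on $\mc A$. The conclusions of Theorem \ref{thmB} depend only on the set $\mc A$, and they now follow from Theorem \ref{finiteindex}.
\end{proof}

\begin{rmk}
In particular the orbits of these thin groups have positive density. The argument says nothing about geometrically finite groups of infinite covolume, whose orbits have density zero.
\end{rmk}

\section{Cuspidal classes at prime points}\label{symbolsec}

\begin{thm}\label{symbols}
Let $\Gamma$ have finite index in $G$, let $\mc A=\Gamma v_0$ be unobstructed, and let $\varphi\colon\Gamma\to\Z$ be a surjective homomorphism that vanishes on unipotent elements. There is an integer $m_0\ge1$ such that
\[
\sum_{\substack{v\in\mc A\cap X\Omega\\ Q(v)\ \mathrm{prime}}}e(\alpha\varphi(v))=o\big(\pi(\mc A,X\Omega)\big)\qquad\text{for every }\alpha\in\R\setminus m_0^{-1}\Z.
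\]
\end{thm}

Theorem \ref{thmC} follows by Weyl's criterion, for every modulus $\ell$ coprime to $m_0$.

\begin{proof}
The closure of $\Gamma$ in $\SL_2(\hat\oo)$ is open. It has finite abelianisation, because the Lie algebra $\mf{sl}_2$ is perfect in characteristic zero and $\SL_2(\oo_{\mf p})$ is perfect for $\N\mf p>3$. So only finitely many characters of $\Gamma$ are trivial on some $\Gamma\cap G(\mf m)$. Hence there is $m_0$ such that $\chi=e(\alpha\varphi)$ is not one of them when $\alpha\notin m_0^{-1}\Z$.

Let $V$ be the space of functions $F\colon G\to\C$ with $F(\gamma g)=\chi(\gamma)F(g)$ for $\gamma\in\Gamma$. Let $G$ act by right translation, and let $\|F\|^2$ be the mean of $|F|^2$ on $\Gamma\backslash G$. If $F\ne0$ is fixed by the normal subgroup $G(\mf m)$, then $\chi$ is trivial on $\Gamma\cap G(\mf m)$. So no such $F$ exists.

Define $f(v)\in V$ by $f(v)(g)=e(\alpha\varphi(gv))$ if $gv\in\mc A$, and $f(v)(g)=0$ otherwise. Then Assumption \ref{hyp} holds. Apply Theorem \ref{main}, evaluate at $g=1$, and use Theorem \ref{finiteindex}.
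\end{proof}

\appendix
\section{A uniform spectral gap}\label{gapsec}

Let $\rho$ be as in Assumption \ref{hyp}. By a \emph{congruence representation} we mean a finite-dimensional unitary representation of $G$ that factors through some $G_{\mf m}=\SL_2(\oo/\mf m)$. In this appendix norms of operators are operator norms. We use three known results.

\begin{enumerate}
\item[(a)] $G$ has property $(\tau)$ with respect to its congruence subgroups; see \cite{Cl} for the general statement. Explicitly, fix a finitely supported symmetric probability measure $\nu$ on $G$, with $\nu(1)\ge1/2$, whose support generates $G$. There is $c>0$ such that $\|\sigma(\nu)\|\le1-c$ for every non-trivial irreducible congruence representation $\sigma$.
\item[(b)] If a unitary representation of a lattice in $\SL_2(\C)$ has no almost invariant vectors, then neither has the induced representation of $\SL_2(\C)$. See \cite[III.(1.11)]{Ma} and \cite{BC}.
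\item[(c)] If a unitary representation $\Pi$ of $\SL_2(\C)$ has no almost invariant vectors, there is $0<\theta<1$ such that $\|\Pi(1_A)\|\ll\vol(A)^{1-\theta}$ for all Borel sets $A$ of finite measure. See \cite{Ne,GN}.
\end{enumerate}

As in \cite{SX}, we combine these with a lower bound for dimensions. The \emph{level} of $\sigma$ is the largest ideal $\mf m$ such that $\sigma$ factors through $G_{\mf m}$.

\begin{lemma}\label{dimension}
An irreducible congruence representation $\sigma$ of level $\mf m$ has dimension $\gg\N\mf m^{1/2}$.
\end{lemma}

\begin{proof}
Write $\sigma=\bigotimes\sigma_{\mf p}$, where $\sigma_{\mf p}$ has level $\mf p^e$ exactly dividing $\mf m$. The kernel of $G_{\mf p^e}\to G_{\mf p^{e-1}}$ is normally generated by its upper unipotent elements. For $e=1$ this is generation by elementary matrices. For $e\ge2$ the kernel is $\mf{sl}_2(\oo/\mf p)$, which is spanned by the conjugates of the upper nilpotent line. So $\sigma_{\mf p}$ is non-trivial on these unipotent elements.

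It follows that the restriction of $\sigma$ to the upper unipotent group $\oo/\mf m$ contains a character $\psi$ that is non-trivial on every non-zero ideal. Conjugating by diagonal matrices, we see that it also contains $\psi(a^2\,\cdot)$ for every $a\in(\oo/\mf m)^\times$. These characters are distinct for distinct $a^2$. The group $(\oo/\mf m)^\times$ has $\N\mf m^{1-o(1)}$ squares.
\end{proof}

\begin{prop}\label{gap}
There is $0<\theta<1$ with the following property. Let $\sigma$ be a congruence representation, and let $\Pi$ be the representation of $\SL_2(\C)$ induced from $\rho\otimes\sigma$. Then $\|\Pi(1_A)\|\ll\vol(A)^{1-\theta}$ for all Borel sets $A$ of finite measure, uniformly in $\sigma$.
\end{prop}

\begin{proof}
We show that $\|(\rho\otimes\sigma)(\nu)\|$ is bounded away from $1$ as $\sigma$ runs over the irreducible congruence representations. The direct sum of all these $\rho\otimes\sigma$ then has no almost invariant vectors, and the proposition follows from (b) and (c).

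For each single $\sigma$, the representation $\rho\otimes\sigma$ is finite-dimensional, and Assumption \ref{hyp} shows that it has no invariant vector. So the norm is less than $1$. We may therefore assume that the level $\mf m$ has large norm.

By (a), there is a positive integer $j\ll\log\N\mf m$ such that the image of $\nu^{*j}$ in $G_{\mf m}$ gives each element mass at most $2/|G_{\mf m}|$. Hence
\[
(\rho\otimes\sigma)(\nu)^j=\sum_{g\in G_{\mf m}}A(g)\otimes\sigma(g),\qquad A(g)\in\operatorname{End}(V),\quad\|A(g)\|\le\frac2{|G_{\mf m}|}.
\]
Let $a(g)$ be a matrix entry of $A(g)$ in an orthonormal basis. Plancherel's formula gives
\[
\dim\sigma\cdot\Big\|\sum_ga(g)\sigma(g)\Big\|^2\le|G_{\mf m}|\sum_g|a(g)|^2\le4.
\]
By Lemma \ref{dimension},
\[
\|(\rho\otimes\sigma)(\nu)^j\|\le2\dim V\,(\dim\sigma)^{-1/2}\le\N\mf m^{-1/5}.
\]
The operator $(\rho\otimes\sigma)(\nu)$ is self-adjoint. Its norm is thus at most $\N\mf m^{-1/(5j)}$, which is bounded away from $1$.
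\end{proof}

\end{document}
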